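\documentclass[reqno]{amsart}
\usepackage{amssymb,mathrsfs,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb R}\def\T{\mathbb T}\def\Z{\mathbb Z}
\def\E{\mathbf E}\def\P{\mathbf P}\def\Q{\mathbf Q}\def\B{\mathbf B}
\def\cA{\mathcal A}\def\cB{\mathcal B}\def\cP{\mathcal P}\def\cH{\mathcal H}
\def\cN{\mathcal N}\def\cG{\mathcal G}\def\cK{\mathcal K}\def\fh{\mathfrak h}
\def\dif{\mathrm d}\def\e{\mathrm e}\def\eps{\varepsilon}\def\1{\mathbf 1}
\def\<{\langle}\def\>{\rangle}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Ent}{Ent}

\begin{document}

\title{Entropy and dimension formulas for stochastic differential equations with $L^p$ drift}
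\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the stochastic flow of
$$\dif X_t=b(X_t)\dif t+\sqrt2\,\dif W_t$$
on the torus $\T^d$, where $b\in L^p$ with $p>d$. This flow is weakly differentiable, but its derivative need not be H\"older continuous, so Pesin theory does not apply to it. We prove that Pesin's entropy formula nevertheless holds for every such $b$. If $b$ has no invariant subspace and the top Lyapunov exponent is not zero, we also prove that the sample measures are exact dimensional, with dimension given by the Kaplan--Yorke formula. Both results come from an anti-concentration estimate for the derivative, which is obtained from a calculus of variations based on time changes.

\medskip\noindent
\textbf{Keywords}: singular drift, Sobolev flow, Pesin's formula, Kaplan--Yorke dimension.

\noindent
\textbf{AMS Mathematics Subject Classification}: 60H10, 37H15, 37A35, 37C45.
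\end{abstract}

\maketitle

\section{Introduction and main results}

Let $d\ge2$ and $\T^d=\R^d/\Z^d$. We are concerned with the stochastic differential equation (SDE)
\begin{equation}\label{SDE}
\dif X_t=b(X_t)\dif t+\sqrt2\,\dif W_t,
\end{equation}
where $W$ is a standard Brownian motion in $\R^d$. The standing assumption on the drift is
\begin{enumerate}[{\bf (H$^b$)}]
\item $b\in L^p(\T^d;\R^d)$ for some $p\in(d,\infty)$.
\end{enumerate}
Strong well-posedness goes back to Veretennikov \cite{Ve} for bounded drifts and to Krylov and R\"ockner \cite{KR} for integrable ones, and it has since reached the critical exponents \cite{Kr,RZ}. Weak differentiability in the starting point was established in \cite{FF,MNP}. Xia, Xie, Zhang and Zhao \cite{XXZZ} unified the bounded and the integrable case by means of localized spaces, which contain all periodic drifts satisfying {\bf (H$^b$)}. Thus \eqref{SDE} generates a flow $\varphi_t$ of maps in $\cap_{q<\infty}W^{1,q}$, although $b$ has no derivative at all.

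\medskip

It is then natural to ask whether this weak derivative governs the dynamics as a classical one does. For singular SDEs, random dynamical systems were constructed in \cite{LSV}, and expansion rates and attractors were studied in \cite{LS}. For smooth systems one knows much more, and two identities are central. Pesin's formula \cite{Pe,Ma} says that entropy is the sum of the positive Lyapunov exponents. The Kaplan--Yorke formula, conjectured in \cite{FKYY}, expresses the dimension of the attracting measure through the same exponents. Ledrappier and Young proved the first identity for random $C^2$ diffeomorphisms \cite{LY1}; see also \cite{LQ,Bi}. They proved the second in \cite{LY2} under an additional nondegeneracy hypothesis, which for SDEs is a hypoellipticity condition on a lifted process.

\medskip

These proofs control distortion through the H\"older continuity of the derivative. In the class $C^1$, Pesin's formula is known under a dominated splitting \cite{ST}. For nonsmooth vector fields, the closest result is the recent theorem of Bru\'e, Colombo and Johansson \cite{BCJ2}. They prove Pesin's formula for incompressible deterministic flows with velocity in $W^{1+\theta,1}$, $\theta>0$, by means of a H\"older estimate of Lusin type for the derivative. For velocities in $W^{1,q}$, $q>1$, they had obtained Ruelle's inequality \cite{BCJ1}. We show that with Brownian noise both identities hold under {\bf (H$^b$)}, where no such H\"older estimate is available.

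\medskip

Let $\mu$ be the unique invariant probability measure of \eqref{SDE} on $\T^d$. Let $(X_t)_{t\in\R}$ be the stationary solution, driven by a two-sided Brownian motion $W$. We write $\varphi_{s,t}$ for the flow from time $s$ to time $t$, and $\varphi_t=\varphi_{0,t}$. If $\alpha_1(M)\ge\alpha_2(M)\ge\cdots$ denote the singular values of a matrix $M$, the Lyapunov exponents are the constants
$$\lambda_i:=\lim_{n\to\infty}\tfrac1n\log\alpha_i(\nabla\varphi_n(X_0)),\qquad i=1,\dots,d.$$
The entropy of the flow \cite{Ki} is
$$h:=\sup_{\cP}\lim_{n\to\infty}\frac1n\,\E H_\mu\Big(\bigvee_{j=0}^{n-1}\varphi_j^{-1}\cP\Big),$$
where $\cP$ runs over the finite Borel partitions of $\T^d$. Our first theorem needs no assumption beyond integrability.

\begin{theorem}\label{Main1}
Under {\bf (H$^b$)}, we have $h=\sum_{i=1}^d\lambda_i^+$.
\end{theorem}

\begin{remark}\rm
Every bounded measurable drift is covered. Even for continuous $b$, the flow need not be of class $C^{1+\alpha}$ for any $\alpha>0$. Indeed, for $b(x)=(\beta(x_2),0)$, the $n$-th Fourier coefficient of $\partial_2\varphi^1_1$ is
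$$2\pi i n\,\hat\beta(n)\int_0^1\e^{2\sqrt2\pi i nW^2_t}\dif t.$$
By It\^o's formula and the Paley--Zygmund inequality, for large $n$ its modulus exceeds $c|\hat\beta(n)|$ with probability at least $c>0$. It remains to take $\beta(x)=\sum_jj^{-2}\cos(2^{j+1}\pi x)$.
\end{remark}

The \emph{sample measure} $\mu_W$ is the conditional law of $X_0$ given $W$. By martingale convergence,
\begin{equation}\label{sample}
\mu_W=\lim_{n\to\infty}(\varphi_{-n,0})_*\mu\quad\text{weakly, a.s.}
\end{equation}
It describes where a cloud of particles accumulates when all of them feel the same noise. Let $j\in\{0,\dots,d\}$ be the largest integer with $\lambda_1+\dots+\lambda_j\ge0$. The \emph{Kaplan--Yorke dimension} is
\begin{equation}\label{KY}
D:=j+\frac{\lambda_1+\dots+\lambda_j}{|\lambda_{j+1}|}\ \text{ if }j<d,\qquad D:=d\ \text{ if }j=d.
\end{equation}

\begin{definition}
A subspace $V\subset\R^d$ is \emph{invariant} if the distribution $\partial_vb$ takes values in $V$ for every $v\in V$. Equivalently, for each $n\in\Z^d$, either $n\perp V$ or $\hat b(n)\in V+iV$. The drift is \emph{irreducible} if $\{0\}$ and $\R^d$ are its only invariant subspaces.
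\end{definition}

\begin{theorem}\label{Main2}
Assume {\bf (H$^b$)}. Almost surely, the following hold for $\mu_W$-almost all $x$.
\begin{enumerate}[(i)]
\item (Upper bound) $\displaystyle\limsup_{r\to0}\frac{\log\mu_W(B_r(x))}{\log r}\le D$.
\item (Dimension formula) If $b$ is irreducible and $\lambda_1\ne0$, then
$$\lim_{r\to0}\frac{\log\mu_W(B_r(x))}{\log r}=D.$$
\end{enumerate}
\end{theorem}

\begin{remark}\rm
(a) Irreducibility holds on an open dense set of drifts. It suffices that the vectors $\operatorname{Re}\hat b(e_1),\dots,\operatorname{Re}\hat b(e_d)$ form a basis and have no zero coordinate. No bracket condition has to be checked, and exponents other than $\lambda_1$ may vanish.

(b) Irreducibility cannot be dropped. The ABC flows with additive noise in \cite{LLZ} preserve volume and have exponents $(\lambda,0,-\lambda)$ with $\lambda>0$. Take the product of such a flow with a diffusion on the circle whose exponent is $-\eps\in(-\lambda,0)$. The sample measures of the product have dimension $3$, while $D=4-\eps/\lambda$.

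(c) We do not settle the case $\lambda_1=0$ of (ii). Our method also uses that $b$ is autonomous and that the noise is additive, so it does not cover the time-dependent and multiplicative equations of \cite{XXZZ}.
\end{remark}

Both theorems rest on one estimate. Let $\Lambda$ be the piecewise linear function on $[0,d]$ with $\Lambda(j)=\lambda_1+\dots+\lambda_j$. For irreducible $b$, $\eta>0$ and large $m$, we find a single event $G$ of probability at least $1-\eta$ such that
\begin{equation}\label{key0}
\E\big(\1_G|\nabla\varphi_m(X_0)v|^{-s}\,\big|\,X_0\big)\le\e^{-m(\Lambda(s)-\eta)}\quad\text{for all unit vectors }v.
\end{equation}
Since $m$ is fixed, differentiability of $\varphi_m$ at one point suffices to transfer \eqref{key0} to pairs of nearby particles, and the Markov property then iterates it. This replaces invariant manifolds and distortion bounds.

To prove \eqref{key0} we must show that the law of $\nabla\varphi_m(X_0)v$ is spread out at exponentially small scales. Malliavin's calculus would require further derivatives of $b$. Instead we keep the path $X$ fixed and vary the speed at which the linearized equation runs along it. This variation is analytic path by path. In law it amounts to a change of diffusivity, which energy estimates control using only $\|b\|_p$.

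Several ingredients have well-known precedents. Bounding entropy below by the volume of dynamical balls is due to Ma\~n\'e \cite{Ma}. Negative moments of the two-point motion are used in \cite{BS}, and the singular value integral \eqref{falc} is Falconer's \cite{Fa}. Variations of time appear on Poisson space in \cite{CP}. The comparison of a law with a smoother one by finite differences follows the spirit of \cite{FP,DR}. Lemma \ref{alg} is an elementary relative of the classification of Lie algebras of infinite type \cite{GQS}. The upper bounds adapt the covering arguments of \cite{Ru,DO,Le}.

\medskip

Section 2 contains facts about the flow and a construction of linear equations with distributional coefficients. Section 3 proves \eqref{key0}. Theorems \ref{Main1} and \ref{Main2} are proved in Sections 4 and 5. We use the following conventions.
\begin{itemize}
\item Constants $C$ may vary from line to line, and $a^+=\max(a,0)$.
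\item $|\cdot|$ denotes the Euclidean norm, the operator norm or Lebesgue measure, and $\dist$ is the distance on $\T^d$.
\item $\vartheta_t$ is the time shift. Maps and paths on $\T^d$ are identified with their lifts to $\R^d$.
\end{itemize}

\section{Preliminaries}

Let $b_n$ be mollifications of $b$, with flows $\varphi^n$. Let $\Q_x$ be the law of $x+\sqrt2W$, and $\Q:=\int_{\T^d}\Q_x\dif x$. The canonical process under $\Q$ is also denoted by $X$. It is stationary on $\T^d$.

\begin{lemma}\label{facts}
Let $T>0$.
\begin{enumerate}[(i)]
\item The map $\varphi_t$ is a.s.\ continuous and in $W^{1,q}_{loc}$, and $\sup_x\E|\nabla\varphi_t(x)|^q<\infty$ for all $q\in[1,\infty)$. For fixed $s,t$, $\varphi_{s+t}=\varphi_{s,s+t}\circ\varphi_s$ a.s. Moreover,
$$\sup_x\E\sup_{t\le T}|\varphi_t^n(x)-\varphi_t(x)|^2\to0.$$
\item For every $q\in\R$ and $x\ne y$ in $\R^d$, $\E|\varphi_1(x)-\varphi_1(y)|^q\le C_q|x-y|^q$.
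\item On $[0,T]$, the laws of $\varphi^n_\cdot(x)$ and $\varphi_\cdot(x)$ are equivalent to $\Q_x$. Their densities have all moments bounded uniformly in $n$ and $x$, and the former converge to the latter in $L^2(\Q_x)$.
\item The transition density of \eqref{SDE} on $\T^d$ at time $1$ is bounded above and away from zero.
\end{enumerate}
\end{lemma}

\begin{proof}
These facts are known. For (i) see \cite[Theorem 1.1]{XXZZ} and the stability estimates in \cite{GL}. Part (iii) follows from Girsanov's theorem and Khasminskii's lemma \cite{KR}. Part (iv) follows from the Gaussian bounds for drifts of Kato class \cite{Zq}.

For (ii) we recall the argument of \cite{Zx}. For large $\kappa$, the solution $u\in W^{2,p}(\T^d)$ of $\kappa u-\Delta u-b\cdot\nabla u=b$ satisfies $\|\nabla u\|_\infty\le\frac12$. The process $Y=X+u(X)$ solves
$$\dif Y=\kappa u(X)\dif t+\sqrt2(I+\nabla u(X))\dif W.$$
We have $|\nabla u(x)-\nabla u(y)|\le|x-y|(g(x)+g(y))$, where $g\in L^p$ is a multiple of the maximal function of $|\nabla^2u|$. Hence for two solutions, until they meet, $\log|Y-Y'|$ is an It\^o process whose drift and variance rate are at most $C(1+g^2(X)+g^2(X'))$. By Khasminskii's estimate \cite[Lemma 4.1]{XXZZ}, the time integral of this bound has all exponential moments, uniformly in the starting points. So the solutions never meet, and (ii) follows because $|Y-Y'|$ is comparable to $|X-X'|$.
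\end{proof}

By (iv), $\mu$ is unique and has a density bounded above and away from zero, and the stationary solution is mixing. By (iii), $\Q$-almost sure statements on a bounded time interval also hold $\P$-almost surely.

Since $p>d$, H\"older's and Sobolev's inequalities give, for every $\eps>0$ and every function $f$ on $\T^d$ with values in a Hilbert space,
\begin{equation}\label{form}
\|\beta f\|_2\le\|\beta\|_p\big(\eps\|\nabla f\|_2+C_\eps\|f\|_2\big).
\end{equation}

We next solve linear equations along the path. Call $\B$ \emph{admissible} if it is a finite sum
$$\B(t,x)=\sum_ic_i(t)\,\partial_{j_i}\beta_i(x),$$
where the $c_i$ are bounded smooth complex functions and the $\beta_i\in L^p(\T^d)$ are square matrices. Put $\|\B\|:=\sup_t\|\B(t)\|_{W^{-1,p}}$. If the $\beta_i$ are smooth, let $A_t=\cA_t[\B]$ be the path functional defined by
$$\dot A_t=\B(t,X_t)A_t,\qquad A_0=I.$$

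\begin{lemma}\label{lin}
(i) For smooth admissible $\B,\B'$ of norm at most $R$, $t\le T$ and $q<\infty$,
$$\|\cA_t[\B]^{\pm1}\|_{L^q(\Q)}\le C,\qquad\|\cA_t[\B]^{\pm1}-\cA_t[\B']^{\pm1}\|_{L^q(\Q)}\le C\|\B-\B'\|,$$
where $C$ depends only on $R,T,q,p$ and the dimensions. Hence mollification defines an invertible matrix $\cA_t[\B]$ for every admissible $\B$, and these bounds persist.

(ii) Let $\B$ be admissible, $A_t=\cA_t[\B]$ and $\psi\in C^\infty(\T^d)$. As $t\to0$,
$$\E_\Q\big[\psi(X_0)(A_t^{\pm1}-I)\big]=\pm\int_0^t\<\B(s),\psi\>\dif s+o(t),\qquad\E_\Q|A_t^{\pm1}-I|^2=o(t).$$
For fixed $\beta_i$, the errors are uniform over all $c_i$ with a common bound.
\end{lemma}

\begin{proof}
(i) Fix $t$ and let $A_{s,t}$ be the solution started from $I$ at time $s$. The function $M(s,x)=\E_\Q(A_{s,t}|X_s=x)$ solves
$$\partial_sM+\Delta M+M\B=0,\qquad M(t)=I.$$
Integration by parts and \eqref{form} give $|\<M\B,M\>|\le\frac12\|\nabla M\|_2^2+C\|M\|_2^2$. Thus $\|M(0)\|_2\le C$, and so $|\E_\Q A_t|\le C$.

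For integer $q$, the matrix $A^{\otimes q}\otimes\bar A^{\otimes q}$ solves an equation of the same type, with coefficient of norm at most $C\|\B\|$. The transpose of $A^{-1}$ does too. This yields the moment bounds. With $\eps=\|\B-\B'\|$, the matrix $(\cA_t[\B]-\cA_t[\B'])/\eps$ is the lower left block of
$$\cA_t\begin{bmatrix}\B&0\\(\B-\B')/\eps&\B'\end{bmatrix},$$
which yields the difference bounds.

(ii) We argue for mollified coefficients, with bounds that do not depend on the mollification. The function $N=M-I$ solves $\partial_sN+\Delta N+N\B+\B=0$ with $N(t)=0$. Split $\B$ into a part bounded by $C_\eps$ and a part of norm at most $\eps$. The energy estimate gives
$$\sup_{s\le t}\|N\|_2^2+\int_0^t\|\nabla N\|_2^2\dif s\le C_\eps t^2+C\eps^2t,$$
so the left side is $o(t)$. Testing the equation against $\psi$, we get
$$\Big|\<N(0),\psi\>-\int_0^t\<\B(s),\psi\>\dif s\Big|\le C\int_0^t\|N\|_{H^1}\dif s=o(t).$$
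This is the first claim for $A_t$. Since $\<\B,1\>=0$, it shows that $\E_\Q(A_t-I)$ and $\E_\Q(A_t\otimes\bar A_t-I)$ are $o(t)$. Expanding $(A_t-I)\otimes(\bar A_t-I)$ gives the second claim. For $A_t^{-1}$, use $-\B^{\mathsf T}$ in place of $\B$.
\end{proof}

\begin{lemma}\label{ident}
Almost surely, $\varphi_t$ is differentiable at $X_0$, and $\nabla\varphi_t(X_0)=\cA_t[\nabla b](X)$. Moreover, for integers $m\ge1$, the function
$$L_m(x):=\sup_{z\ne0}\frac{|\varphi_m(x+z)-\varphi_m(x)|}{|z|}$$
satisfies $\|\log^+L_m(X_0)\|_{L^2(\P)}\le Cm$.
\end{lemma}

\begin{proof}
Let $X^n=\varphi^n_\cdot(X_0)$ and $f_n=\cA_t[\nabla b_n]$, so that $\nabla\varphi^n_t(X_0)=f_n(X^n)$. By Lemmas \ref{facts}(iii) and \ref{lin}(i), $f_n(X^n)-f_l(X^n)\to0$ in $L^2$ as $n,l\to\infty$. For fixed $l$, the functional $f_l$ is bounded and continuous, so $f_l(X^n)\to f_l(X)$ in $L^2$. Hence $\nabla\varphi^n_t(X_0)\to\cA_t[\nabla b](X)$ in $L^2$. Since $\varphi^n_t\to\varphi_t$ in $L^2(\mu\otimes\P)$, this identifies the weak gradient.

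A continuous $W^{1,q}$ map with $q>d$ is differentiable almost everywhere, and its derivative is the weak gradient \cite{EG}. By Morrey's inequality, $L_1^q$ is at most a constant times the maximal function of $|\nabla\varphi_1|^q$. So $L_1(X_0)\in L^{2q}(\P)$. Finally, $L_m(X_0)\le\prod_{j<m}L_1(X_0)\circ\vartheta_j$.
\end{proof}

In particular, the exponents $\lambda_i$ exist and are finite constants, by the subadditive ergodic theorem.

\begin{lemma}\label{quot}
Let $V'\subset V$ be invariant subspaces. Let $F$ be the orthogonal complement of $V'$ in $V$, and $\Pi$ the orthogonal projection onto $F$. Put
$$\Delta_t(x,z):=\Pi\big(\varphi_t(x+z)-\varphi_t(x)\big),\qquad z\in F.$$
\begin{enumerate}[(i)]
\item Almost surely, $\varphi_t(x+v)-\varphi_t(x)\in V$ for all $x$ and $v\in V$. The same holds for $V'$.
\item Almost surely, $\Pi\nabla\varphi_t(X_0)|_F=\cA_t[\Pi\nabla b|_F](X)$.
\item There is $C_1\ge0$ such that $\E|\Delta_m(x,z)|^{-s}\le\e^{C_1m}|z|^{-s}$ for all $s\in[0,d]$, $x\in\R^d$, $z\in F\setminus\{0\}$ and integers $m\ge1$.
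\end{enumerate}
\end{lemma}

\begin{proof}
The subspaces are invariant for $b_n$ as well. For $b_n$, the equation modulo $V$ is closed, so is the equation modulo $V'$, and $\nabla b_n$ is block triangular. This gives (i) and (ii) for $b_n$, and we pass to the limit.

Let $\Pi'$ project orthogonally onto $(V')^\perp$, and let $\bar\varphi$ be the flow with drift $\Pi'b$. The same approximation shows that $\Pi'\bar\varphi_t=\Pi'\varphi_t$, while $\bar\varphi_t$ acts by translation in the directions of $V'$. Therefore $\Delta_t(x,z)=\bar\varphi_t(x+z)-\bar\varphi_t(x)$. Apply Lemma \ref{facts}(ii) to $\bar\varphi$ with $q=-d$, iterate $m$ times, and use Jensen's inequality.
\end{proof}

\section{An anti-concentration estimate for the derivative}

In this section $F\subset\R^d$ is a subspace of dimension $k\ge1$, with orthogonal projection $\Pi$. We put
$$B:=\Pi\nabla b|_F,\qquad A_t:=\cA_t[B],\qquad\cB:=\{\<B,\psi\>:\psi\in C^\infty(\T^d)\}\subset\End(F),$$
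and we assume
\begin{enumerate}[{\bf (H$^F$)}]
\item no subspace of $F$ other than $\{0\}$ and $F$ is invariant under $\cB$.
\end{enumerate}
Let $\lambda^F_1\ge\dots\ge\lambda^F_k$ be the Lyapunov exponents of $A_n$ under $\P$. For an integer $j<k$ and $s\in[j,j+1]$, put
$$\Lambda_F(s):=\lambda_1^F+\dots+\lambda_j^F+(s-j)\lambda_{j+1}^F,\qquad\Psi_s(M):=\alpha_1(M)\cdots\alpha_j(M)\,\alpha_{j+1}(M)^{s-j}.$$

\begin{theorem}\label{key}
Assume {\bf (H$^b$)} and {\bf (H$^F$)}. Let $s\in[0,k]$ and $\eta\in(0,1)$. For every sufficiently large integer $m$, there is an event $G\in\sigma(X_t,\,0\le t\le m)$ with $\P(G)\ge1-\eta$ such that, for almost every $x$ and all unit vectors $v\in F$,
$$\E\big(\1_G|A_mv|^{-s}\,\big|\,X_0=x\big)\le\e^{-m(\Lambda_F(s)-\eta)}.$$
\end{theorem}

For $k=1$ it suffices to take $G=\{|A_m|\ge\e^{m(\lambda_1^F-\eta)}\}$. So we assume $k\ge2$ from now on.

\subsection{Nondegeneracy of the variations}

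\begin{lemma}\label{alg}
Let $\fh\subset\End(F)$ be a linear subspace with $\cB\subset\fh$ and $[\cB,\fh]\subset\fh$. Then $\fh v=F$ for every nonzero $v\in F$.
\end{lemma}

\begin{proof}
If $\psi(x)$ is $\cos(2\pi n\cdot x)$ or $\sin(2\pi n\cdot x)$, then $\<B,\psi\>$ has the form $a\otimes\Pi n$. These matrices span $\cB$, and $\cB\ne\{0\}$ by {\bf (H$^F$)}. So $\cB$ contains a matrix $a\otimes a'$ with $a,a'\in F\setminus\{0\}$.

Let $\Gamma$ be the connected Lie group generated by $\exp\cB$. It normalizes $\fh$. If $\zeta\in F$ is orthogonal to $\fh v$, then
$$0=\<\zeta,g(a\otimes a')g^{-1}v\>=\<\zeta,ga\>\,\<a',g^{-1}v\>\qquad\text{for all }g\in\Gamma.$$
Both factors are real analytic on $\Gamma$, so one of them vanishes identically. By {\bf (H$^F$)}, each of $\Gamma a$ and $\Gamma v$ spans $F$. Since $a'\ne0$, it follows that $\zeta=0$.
\end{proof}

For $\chi\in C_c^\infty(0,t)$, let $K_t(\chi)$ be the lower left block of $\cA_t\left[\begin{smallmatrix}B&0\\\chi B&B\end{smallmatrix}\right]$, and put $I(\chi):=A_t^{-1}K_t(\chi)$. When $b$ is smooth,
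$$K_t(\chi)=\frac{\dif}{\dif\eps}\Big|_{\eps=0}\cA_t[(1+\eps\chi)B],\qquad I(\chi)=\int_0^t\chi(s)A_s^{-1}B(X_s)A_s\dif s.$$
By Lemma \ref{lin}(i), the following properties pass to general $b$. The variable $I(\chi)$ does not depend on $t$. The map $\chi\mapsto I(\chi)$ is linear, and for fixed $t$ it is continuous from the supremum norm to $L^2(\Q)$. Almost surely,
\begin{equation}\label{coc}
A_{t+s}=(A_s\circ\vartheta_t)A_t,\qquad I(\chi(\cdot-t))=A_t^{-1}(I(\chi)\circ\vartheta_t)A_t.
\end{equation}

\begin{lemma}\label{nondeg}
For every $\eps>0$ there are an integer $T$ and functions $\chi_1,\dots,\chi_N\in C_c^\infty(1,T)$ with zero integral such that
$$\P\big(I(\chi_1)v,\dots,I(\chi_N)v\text{ span }F\text{ for every }v\ne0\big)\ge1-\eps.$$
\end{lemma}

\begin{proof}
We work under $\Q$ in the first two steps. For each integer $t\ge1$, choose a countable set $\mathcal D_t$ that is dense in $C_c^\infty(0,t)$ for the supremum norm, with $\mathcal D_t\subset\mathcal D_{t+1}$. Define random subspaces of $\R\oplus\End(F)$ by
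$$S_t:=\operatorname{span}\Big\{\Big(\int\chi,\ I(\chi)\Big):\chi\in\mathcal D_t\Big\},\qquad S:=\bigcup_tS_t.$$
By continuity, $(\int\chi,I(\chi))\in S$ a.s.\ for each fixed $\chi\in C_c^\infty(0,\infty)$. Write $\Ad(g)(r,e)=(r,geg^{-1})$.

\medskip\noindent
(i) We show that $S$ is deterministic. By \eqref{coc}, $S\circ\vartheta_t\subset\Ad(A_t)S$. The two sides have dimensions with the same law, so
\begin{equation}\label{inv}
S\circ\vartheta_t=\Ad(A_t)S\quad\text{a.s., for each }t>0.
\end{equation}
Let $\pi_x$ be the law of $S$ given $X_0=x$. Given the path up to an integer time $t$, the subspace $S\circ\vartheta_t$ has law $\pi_{X_t}$. By \eqref{inv} it equals $\Ad(A_t)S_t$, which is determined by that part of the path, with probability $\Q(S_t=S)$. Since $X_t$ is uniform on $\T^d$, the mass of the largest atom of $\pi_x$ has average at least $\Q(S_t=S)$. This probability tends to $1$. Hence $S$ is a function of $X_0$.

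Let $P(X_0)$ be the orthogonal projection onto $S$. By \eqref{inv}, $|P(X_t)-P(X_0)|\le C|A_t-I|$. Parseval's identity and Lemma \ref{lin}(ii) now give
$$\sum_{n\in\Z^d}\big(1-\e^{-4\pi^2|n|^2t}\big)|\hat P(n)|^2=o(t).$$
So $P$ is constant.

\medskip\noindent
(ii) Fix $\chi\in C_c^\infty(0,1)$ with $\int\chi=1$, and put $\chi^{(t)}=\chi(\cdot/t)$. Then $(t,I(\chi^{(t)}))\in S$. By Lemma \ref{lin}(ii), the second moments of $K_t(\chi^{(t)})$ and of $A_t^{-1}-I$ are $o(t)$, and therefore
$$\E_\Q[\psi(X_0)I(\chi^{(t)})]=\E_\Q[\psi(X_0)K_t(\chi^{(t)})]+o(t)=t\<B,\psi\>+o(t).$$
Thus $(\int\psi,\<B,\psi\>)\in S$ for all real smooth $\psi$. The choice $\psi=1$ gives $(1,0)\in S$. Hence $S=\R\oplus\fh$ with $\cB\subset\fh$.

For $e\in\fh$, \eqref{inv} shows that $\fh$ contains
$$A_teA_t^{-1}-e=(A_t-I)e+e(A_t^{-1}-I)+(A_t-I)e(A_t^{-1}-I).$$
Multiply by $\psi(X_0)/t$, take expectations and let $t\to0$. This gives $[\<B,\psi\>,e]\in\fh$. By Lemma \ref{alg}, $\fh v=F$ for all $v\ne0$.

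\medskip\noindent
(iii) For some $t_0$, the pairs $(\int\chi,I(\chi))$ coming from a fixed finite subset of $\mathcal D_{t_0}$ span $S$ with positive probability. Within the linear span of this subset, choose a basis $\chi^1,\dots,\chi^{N_0}$ of the functions with zero integral. The event that the $I(\chi^i)$ span $\fh$ has positive probability under $\Q$, hence under $\P$.

By ergodicity, for large $T$, with $\P$-probability at least $1-\eps$ this event occurs after some shift $j\in\{1,\dots,T-t_0\}$. By \eqref{coc}, the matrices $I(\chi^i(\cdot-j))$ then span $A_j^{-1}\fh A_j$, and $A_j^{-1}\fh A_jv=F$ for all $v\neq0$. So the functions $\chi^i(\cdot-j)$, for all $i$ and $j$, have the required property.
\end{proof}

\subsection{Smoothness of the law under time changes}

Put $\ell=k^2$, and write $\xi:=(X_0,X_T)\in\T^d\times\T^d$. In the next lemma, the number of derivatives of the test function does not grow with the order $J$ of the difference.

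\begin{lemma}\label{clock}
Let $\chi\in C_c^\infty(1,T)$ satisfy $\int\chi=0$ and $|\chi|\le1$. Let $J\ge1$, and let $\mathsf K\subset GL(F)$ be compact. Let $\Phi(\xi,M)$ be a Borel function that is smooth in $M$ and vanishes for $M\notin\mathsf K$. Then for $0<\delta\le1/(2J)$,
$$\Big|\sum_{j=0}^J(-1)^j\binom Jj\E\,\Phi\big(\xi,\cA_T[(1+j\delta\chi)B]\big)\Big|\le C\delta^J\sup_\xi\|\Phi(\xi,\cdot)\|_{C^\ell}.$$
The constant depends only on $d,p,\|b\|_p,T,J,\mathsf K$ and an upper bound for $\|\chi\|_{C^J}$.
\end{lemma}

\begin{proof}
By Lemmas \ref{facts}(iii) and \ref{lin}(i), we may replace $b$ by $b_n$, both in the SDE and in $B$. So assume that $b$ is smooth. We fix $X_0=x_0$ and regard $\Phi$ as a function of $(X_T,M)$. Since $X_T$ has a density, mollification allows us to assume that $\Phi$ is smooth in both variables.

Put $\mathscr L=\Delta+b\cdot\nabla$ and
$$\mathscr Vf(x,M)=\frac{\dif}{\dif r}\Big|_{r=0}f(x,\e^{rB(x)}M).$$
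For $|\eps|\le\frac12$, let $u_\eps$ solve the backward Kolmogorov equation
$$\partial_tu_\eps+\mathscr Lu_\eps+(1+\eps\chi(t))\mathscr Vu_\eps=0,\qquad u_\eps(T)=\Phi.$$
It is smooth in all variables, including $\eps$, and has compact support in $M\in GL(F)$. Since $\chi=0$ on $[0,1]$,
$$g(\eps):=\E_{x_0}\Phi\big(X_T,\cA_T[(1+\eps\chi)B]\big)=\E_{x_0}u_\eps(1,X_1,A_1),$$
and $(X_1,A_1)$ does not depend on $\eps$.

The map $\tau_\eps(t)=t+\eps\int_0^t\chi$ is a diffeomorphism of $[1,T]$ that fixes both endpoints. The function $v(s)=u_\eps(\tau_\eps^{-1}(s))$ satisfies $v(1)=u_\eps(1)$ and
\begin{equation}\label{tc}
\partial_sv+a_\eps(s)\mathscr Lv+\mathscr Vv=0,\qquad v(T)=\Phi,\qquad a_\eps:=\frac1{1+\eps\chi\circ\tau_\eps^{-1}}.
\end{equation}
Here $\frac23\le a_\eps\le2$, and the $\eps$-derivatives of $a_\eps$ up to order $J$ are bounded. The parameter has now been removed from the singular term $\mathscr V$.

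Let $\cH$ be the $L^2$-Sobolev space of order $\ell$ on $GL(F)$, defined with left Haar measure and left invariant vector fields. Left translations are isometries of $\cH$. This has two consequences. First, $\<\mathscr Vf(x,\cdot),f(x,\cdot)\>_\cH=0$ for every $x$. Second, the local Sobolev embedding gives $\sup|f|\le C\|f\|_\cH$. Moreover, by \eqref{form}, in $L^2(\T^d;\cH)$ we have
$$\<\mathscr Lf,f\>\le-\tfrac12\|\nabla_xf\|^2+C\|f\|^2,\qquad|\<\mathscr Lf,f'\>|\le C\|f\|_{H^1(\T^d;\cH)}\|f'\|_{H^1(\T^d;\cH)}.$$
For $1\le j\le J$, differentiation of \eqref{tc} shows that $v_j=\partial_\eps^jv$ solves
$$\partial_sv_j+a_\eps\mathscr Lv_j+\mathscr Vv_j=-\sum_{i<j}\binom ji(\partial_\eps^{j-i}a_\eps)\mathscr Lv_i,\qquad v_j(T)=0.$$
The energy estimate and induction on $j=0,\dots,J$ therefore give
$$\sup_s\|v_j(s)\|^2_{L^2(\T^d;\cH)}+\int_1^T\|v_j(s)\|^2_{H^1(\T^d;\cH)}\dif s\le C\|\Phi\|_{L^2(\T^d;\cH)}^2.$$
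By Lemma \ref{facts}(iii) and the Cauchy--Schwarz inequality,
$$|g^{(J)}(\eps)|\le C\,\E_{x_0}\|v_J(1,X_1,\cdot)\|_\cH\le C\|v_J(1)\|_{L^2(\T^d;\cH)}\le C\sup_x\|\Phi(x,\cdot)\|_{C^\ell}.$$
The $J$-th difference of $g$ with step $\delta$ is at most $\delta^J\sup|g^{(J)}|$. It remains to integrate in $x_0$.
\end{proof}

\subsection{Proof of Theorem \ref{key}}

We first show that, off one event of small probability, $A_Tv$ behaves at a given small scale as if it had a bounded density.

\begin{lemma}\label{spread}
Let $s\in[0,k]$ and $\eta\in(0,1)$. There is an integer $T$ with the following property. For each sufficiently small $\rho>0$, there is an event $\cG\in\sigma(\xi,A_T)$ with $\P(\cG)\ge1-\eta$ such that, for almost every value of $\xi=(X_0,X_T)$,
$$\E\big(\1_\cG|MA_Tv|^{-s}\,\big|\,\xi\big)\le\frac{\rho^{-\eta}}{\Psi_s(M)}$$
for all unit vectors $v$ and all $M\in GL(F)$ with $|M||M^{-1}|\le\rho^{-1/2}$.
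\end{lemma}

\begin{proof}
Put $\delta=\rho^{\eta/(2k)}$ and choose an integer $J>2k\ell/\eta$, so that $\delta^J\rho^{-\ell}\to0$ as $\rho\to0$. Take $T$ and $\chi_1,\dots,\chi_N$ from Lemma \ref{nondeg} with $\eps=2^{-J-4}\eta$, normalized so that $\sum_i\|\chi_i\|_\infty\le1$. No constant below depends on $\rho$, $v$ or $M$.

\medskip\noindent
(i) For $y\in\mathbb C^N$, put
$$A(y):=\cA_T\Big[\Big(1+\sum_iy_i\chi_i\Big)B\Big].$$
For $b_n$ in place of $b$, this is an entire function of $y$. By Lemma \ref{lin}(i), these functions form a Cauchy sequence in $L^2(\Q;L^2(U))$ for every ball $U\subset\mathbb C^N$. Hence $A(\cdot)$ has an entire version, with $A(0)=A_T$ and $\partial_iA(0)=A_TI(\chi_i)$. From now on $y$ is real.

Let $\cN$ be the event on which
$$|A_T^{\pm1}|\le R,\qquad\|A(\cdot)\|_{C^2(|y|\le1)}\le R,\qquad\min_{|\zeta|=|v|=1}\sum_i\<\zeta,\partial_iA(0)v\>^2\ge R^{-2}.$$
We fix $R$ so large that $\P(\cN^c)\le2^{-J-3}\eta$. Let $Y$ be uniform in the unit ball of $\R^N$ and independent of $X$.

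Fix a path in $\cN$ and a unit vector $v$, and put $f(y)=A(y)v$. Let $U_0$ be the orthogonal complement of $\ker\nabla f(0)$. It has dimension $k$, and $|\nabla f(0)y|\ge|y|/R$ for $y\in U_0$. For small $\delta$, we have $|\nabla f-\nabla f(0)|\le1/(2R)$ on the ball $\{|y|\le J\delta\}$. So $|f(y)-f(y')|\ge|y-y'|/(2R)$ on every slice of this ball parallel to $U_0$. By Fubini's theorem, for $1\le j\le J$ the vector $A(j\delta Y)v$ has a density bounded by $C\delta^{-k}$. It lies in the annulus $\mathcal R=\{z\in F:(2R)^{-1}\le|z|\le2R\}$.

Let $\nu_\xi$ be the law of $A_T$ given $\xi$, and define
$$\nu'_\xi:=\sum_{j=1}^J\binom Jj\P\big(\cN\cap\{A(j\delta Y)\in\cdot\,\}\,\big|\,\xi\big).$$
We have shown that, for all unit vectors $v$,
\begin{equation}\label{nup}
\int|MAv|^{-s}\nu'_\xi(\dif A)\le C\delta^{-k}\int_{\mathcal R}|Mz|^{-s}\dif z.
\end{equation}
For every $r>0$,
$$|\{z\in\mathcal R:|Mz|\le r\}|\le C\prod_{i=1}^k\min\big(1,r/\alpha_i(M)\big)\le Cr^s/\Psi_s(M).$$
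On $\mathcal R$, the function $|Mz|$ ranges over at most $C\log(1/\rho)$ dyadic intervals. Summing over them gives
\begin{equation}\label{falc}
\int_{\mathcal R}|Mz|^{-s}\dif z\le\frac{C\log(1/\rho)}{\Psi_s(M)}.
\end{equation}

\medskip\noindent
(ii) We now compare $\nu_\xi$ with $\nu'_\xi$. Tile $\End(F)$ by cubes of side $\rho$, and keep those that meet $\{|A^{\pm1}|\le R\}$. Let $q^*$ be the cube concentric with $q$ of side $3\rho$. For small $\rho$, all these cubes lie in $\mathsf K=\{|A^{\pm1}|\le2R\}$.

Call $q$ \emph{heavy} for $\xi$ if $\nu_\xi(q)>2\nu'_\xi(q^*)$, and let $Z_\xi$ be the union of the heavy cubes. Mollifying the indicator of a neighbourhood of $Z_\xi$, we obtain a Borel function $\Phi$ with
$$\1_{Z_\xi}\le\Phi(\xi,\cdot)\le\min\Big(1,\sum_{q\text{ heavy}}\1_{q^*}\Big),\qquad\|\Phi(\xi,\cdot)\|_{C^\ell}\le C\rho^{-\ell}.$$
Apply Lemma \ref{clock} with $\chi=\sum_iY_i\chi_i$ and average over $Y$. For $\pi:=\P(A_T\in Z_\xi)$ we get
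\begin{align*}
\pi&\le\sum_{j=1}^J\binom Jj\E\,\Phi(\xi,A(j\delta Y))+C\delta^J\rho^{-\ell}\\
&\le\E\sum_{q\text{ heavy}}\nu'_\xi(q^*)+2^J\P(\cN^c)+C\delta^J\rho^{-\ell}
\le\frac\pi2+\frac\eta8+C\delta^J\rho^{-\ell}.
\end{align*}
So $\pi\le\eta/2$ for small $\rho$. Therefore the event
$$\cG:=\{|A_T^{\pm1}|\le R,\ A_T\notin Z_\xi\}$$
has probability at least $1-\eta$. It does not depend on $v$ or $M$.

\medskip\noindent
(iii) If $A\in q$ and $A'\in q^*$, then for small $\rho$,
$$|MAv-MA'v|\le C\rho|M|\le C\rho^{1/2}|M^{-1}|^{-1}\le\tfrac12|MA'v|.$$
The cubes $q^*$ have bounded overlap, so
$$\E\big(\1_\cG|MA_Tv|^{-s}\big|\xi\big)\le2\sum_{q\text{ not heavy}}\nu'_\xi(q^*)\sup_{A\in q}|MAv|^{-s}\le C\int|MA'v|^{-s}\nu'_\xi(\dif A').$$
By \eqref{nup} and \eqref{falc}, this is at most $C\rho^{-\eta/2}\log(1/\rho)/\Psi_s(M)$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{key}]
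Put $\kappa=1+\max_i|\lambda_i^F|$ and $\rho=\e^{-4\kappa m}$. Take $T$ and $\cG$ from Lemma \ref{spread}, with $\eta/(8\kappa)$ in place of $\eta$. By \eqref{coc}, $A_m=MA_T$ with $M=A_{m-T}\circ\vartheta_T$. Define
$$G:=\cG\cap\big\{|M^{\pm1}|\le\e^{\kappa m},\ \Psi_s(M)\ge\e^{m(\Lambda_F(s)-\eta/2)}\big\}.$$
Since $T$ is fixed, the second event has probability tending to $1$ as $m\to\infty$. So $\P(G)\ge1-\eta$ for large $m$. By the Markov property, $M$ and $A_T$ are conditionally independent given $\xi$. Conditioning on $(\xi,M)$ and using Lemma \ref{spread}, we obtain the bound $\e^{m\eta/2}\e^{-m(\Lambda_F(s)-\eta/2)}$.
\end{proof}

\section{Entropy: Proof of Theorem \ref{Main1}}

We first pass from the derivative to pairs of points.

\begin{lemma}\label{two}
In the setting of Lemma \ref{quot}, assume {\bf (H$^F$)}. Let $s\in[0,k]$ and $\eta\in(0,1)$. For every sufficiently large integer $m$, there are $r_0>0$ and a Borel weight $w=w(x,W|_{[0,m]})\in(0,1]$, $x\in\T^d$, such that
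$$\E\log\frac1{w(X_0,W)}\le\eta m$$
and, for almost every $x$ and all $z\in F$ with $0<|z|\le r_0$,
\begin{equation}\label{contr}
\E\big(w(x,W)\,|\Delta_m(x,z)|^{-s}\big)\le\e^{-m(\Lambda_F(s)-\eta)}|z|^{-s}.
\end{equation}
\end{lemma}

\begin{proof}
Put $C_2=1+C_1+\sum_i|\lambda^F_i|$ and $\eta'=\eta/(2C_2)$. Take $G$ from Theorem \ref{key} with $\eta'$. By Lemmas \ref{ident} and \ref{quot}(ii), for small $r_0$ the event
$$G':=\Big\{|\Delta_m(X_0,z)-A_mz|\le\frac{|z|}{2|A_m^{-1}|}\ \text{ for all }z\in F,\ |z|\le r_0\Big\}$$
has probability at least $1-\eta'$. On this event $|\Delta_m(X_0,z)|\ge\frac12|A_mz|$.

Let $w=1$ on $G\cap G'$ and $w=\e^{-C_2m}$ elsewhere. Then $\E\log(1/w)\le2\eta'C_2m=\eta m$. By Theorem \ref{key} and Lemma \ref{quot}(iii), the left side of \eqref{contr} is at most
$$\big(2^d\e^{-m(\Lambda_F(s)-\eta')}+\e^{-(C_2-C_1)m}\big)|z|^{-s}.$$
Since $C_2-C_1\ge\Lambda_F(s)$ and $\eta'\le\eta/2$, this gives \eqref{contr} for large $m$.
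\end{proof}

The next lemma yields the upper bounds in both theorems. For $\lambda\le0$, put
$$\Sigma(\lambda):=\sum_{i=1}^d(\lambda_i-\lambda)^+.$$

\begin{lemma}\label{cover}
Let $\lambda\le0$ and $\eta>0$. For every sufficiently large integer $m$, there are $r_0>0$ and a Borel function $c=c(x,W|_{[0,m]})\ge0$ with $\E c(X_0,W)<m(\Sigma(\lambda)+\eta)$ and the following property. Almost surely, for all $r\le r_0$ and $n\ge1$, the set
$$\cK_n:=\Big\{x\in\T^d:\sum_{j=0}^{n-1}c(\varphi_{jm}(x),\vartheta_{jm}W)\le nm(\Sigma(\lambda)+\eta)\Big\}$$
is covered by at most $Cr^{-d}\e^{nm(\Sigma(\lambda)+\eta)}$ sets $U$ such that $\diam\varphi_{jm}(U)\le r\e^{jm\lambda}$ for $0\le j\le n$.
\end{lemma}

\begin{proof}
Put $\varkappa=\e^{m\lambda}\le1$ and $\eta'=\eta/(2d)$, and let $r_0<\frac14$. We attach a symbol $a(x)$ to each point. Let $a(x)=0$ if $\varphi_m$ has a derivative $A$ at $x$ such that
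$$\alpha_i(A)\le\e^{m(\lambda_i+\eta')}\ \text{ for all }i,\qquad|\varphi_m(x+z)-\varphi_m(x)-Az|\le\varkappa|z|\ \text{ for }|z|\le r_0.$$
Otherwise let $a(x)$ be the least integer $a\ge1$ with $L_m(x)\le\e^a$. If there is none, put $a(x)=c(x,W)=\infty$.

Suppose that $\diam U\le r\le r_0$ and that all points of $U$ have the same finite symbol $a$. Fix $x\in U$. If $a=0$, then $\varphi_m(U)$ lies within distance $\varkappa r$ of an ellipsoid with semi-axes $r\alpha_i(A)$. If $a\ge1$, it lies in a ball of radius $\e^ar$. So it is covered by at most $N(a)$ sets of diameter at most $\varkappa r$, where
$$N(0):=C_d\,\e^{m(\Sigma(\lambda)+d\eta')},\qquad N(a):=C_d(\e^a/\varkappa)^d\quad(a\ge1).$$
Define $c:=\log N(a)+a+1$. By Lemma \ref{ident} and the Cauchy--Schwarz inequality,
$$\E c(X_0,W)\le m(\Sigma(\lambda)+\eta/2)+C+Cm\,\P(a(X_0)\ge1)^{1/2},$$
with $C$ independent of $m$ and $r_0$. The last probability is as small as we wish if first $m$ is large and then $r_0$ is small. This gives the bound on $\E c$.

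Now divide $\T^d$ into at most $Cr^{-d}$ sets of diameter at most $r$, and iterate the covering. The points of one such set that have successive symbols $a_0,\dots,a_{n-1}$ are covered by $\prod_jN(a_j)$ sets $U$ with the stated property. For a word that occurs in $\cK_n$,
$$\prod_jN(a_j)\le\e^{nm(\Sigma(\lambda)+\eta)}\prod_j\e^{-a_j-1}.$$
Since $\sum_{a\ge0}\e^{-a-1}<1$, summing over all words proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main1}]
Write $W^+=(W_t)_{t\ge0}$, which is independent of $X_0$. For a finite partition $\cP$, put
$$h_m(\cP):=\lim_{n\to\infty}\frac1nH\big(\cP(X_0),\cP(X_m),\dots,\cP(X_{nm})\,\big|\,W^+\big).$$
We use two standard facts about the entropy of random maps \cite{Ki,LQ}. First, $\sup_\cP h_m(\cP)=mh$. Second, this supremum is the limit along the partitions into dyadic cubes.

\medskip\noindent
(i) (Upper bound) Apply Lemma \ref{cover} with $\lambda=0$. Let $\cP$ be a dyadic partition, and let $r\le r_0$ be smaller than the side of its cubes. Each covering set $U$ meets at most $2^{d(n+1)}$ atoms of $\bigvee_{j=0}^n\varphi_{jm}^{-1}\cP$. By the ergodic theorem, $\P(X_0\notin\cK_n)\to0$, so the complement of $\cK_n$ contributes $o(n)$ to the entropy. Therefore
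$$h_m(\cP)\le m(\Sigma(0)+\eta)+d\log2.$$
Refining $\cP$, then letting $m\to\infty$ and $\eta\to0$, we get $h\le\Sigma(0)=\sum_i\lambda_i^+$.

\medskip\noindent
(ii) (Reduction to irreducible blocks) Choose a maximal chain of invariant subspaces
$$\{0\}=V_0\subsetneq V_1\subsetneq\dots\subsetneq V_l=\R^d.$$
Let $F_i$ be the orthogonal complement of $V_{i-1}$ in $V_i$, with orthogonal projection $\Pi_i$. By maximality, each $F_i$ satisfies {\bf (H$^F$)}. Put $\Sigma_i=\sum_j(\lambda_j^{F_i})^+$.

By Lemma \ref{quot}, $\nabla\varphi_n(X_0)$ is block triangular, with diagonal blocks $\cA_n[\Pi_i\nabla b|_{F_i}]$. The top exponent of an integrable block triangular cocycle is the largest of the top exponents of its diagonal blocks \cite{FK}. Applying this to the exterior powers, we get
\begin{equation}\label{blocks}
\sum_{i=1}^d\lambda_i^+\le\sum_{i=1}^l\Sigma_i.
\end{equation}
Fix $\eta\in(0,1)$ and choose $s_i\in[0,\dim F_i)$ with $\Lambda_{F_i}(s_i)\ge\Sigma_i-\eta$. Apply Lemma \ref{two} to each $F_i$, with a common large $m$ and a common $r_0$.

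\medskip\noindent
(iii) (Volume of dynamical balls) Fix $i$. For $z\in F_i$, put $Z_j(z)=\Delta_{jm}(X_0,z)$ and
$$\mathcal O^i_n:=\{z\in F_i:|Z_j(z)|\le r_0\text{ for }0\le j\le n\}.$$
By Lemma \ref{quot}(i), $\varphi_{jm}(X_0+z)$ differs from $X_{jm}+Z_j(z)$ by an element of $V_{i-1}$, and such an element does not affect later values of the $F_i$-component. Thus $Z_{j+1}$ equals $\Delta_m(X_{jm},Z_j)$, computed with the noise $\vartheta_{jm}W$.

Put $w_j=w(X_{jm},\vartheta_{jm}W)$ and $\gamma=\e^{-m(\Lambda_{F_i}(s_i)-\eta)}$. Each $X_{jm}$ has law $\mu$ and is independent of the later noise. So we can apply \eqref{contr} $n$ times, which gives
$$\E\big(w_0\cdots w_{n-1}\1_{\{z\in\mathcal O_n^i\}}\big)\le\gamma^n(r_0/|z|)^{s_i}.$$
Since $s_i<\dim F_i$, integration over $|z|\le r_0$ yields $\E(w_0\cdots w_{n-1}|\mathcal O^i_n|)\le C\gamma^n$. By Jensen's inequality and the bound on $\E\log(1/w)$,
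\begin{equation}\label{vol}
\E\log|\mathcal O_n^i|\le\log C+n\log\gamma+nm\eta\le\log C-nm(\Sigma_i-3\eta).
\end{equation}

\medskip\noindent
(iv) (Lower bound) Let $\cP$ be a dyadic partition of diameter at most $r_0$, and extend it periodically to $\R^d$. Lift $X$ to $\R^d$ with $X_0\in[0,1)^d$. Let $O$ be the list of the cubes of $\R^d$ that contain $X_0,X_m,\dots,X_{nm}$.

This list is determined by the cubes on the torus and by the increments of the integer part of $X_{jm}$. These increments are identically distributed, with first moment at most $Cm$. So each of them has entropy at most $C_3\log m$, where $C_3$ depends only on $b$ and $d$. Hence
\begin{equation}\label{lift}
\limsup_{n\to\infty}\tfrac1nH(O|W^+)\le mh+C_3\log m.
\end{equation}
Let $\Ent$ denote differential entropy, and put $x^i=\Pi_iX_0$. The list $O$ is a function of $(X_0,W^+)$, and $\Ent(X_0)$ is finite. By the chain rule,
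\begin{equation}\label{chain}
H(O|W^+)=\Ent(X_0)-\sum_{i=1}^l\Ent\big(x^i\,\big|\,x^{i+1},\dots,x^l,O,W^+\big).
\end{equation}
Let $X_0'$ be a conditionally independent copy of $X_0$ given $(x^{i+1},\dots,x^l,O,W^+)$. Then $X_0'-X_0\in V_i$, and $|\varphi_{jm}(X_0')-\varphi_{jm}(X_0)|\le r_0$ for $0\le j\le n$. By Lemma \ref{quot}(i), it follows that $\Pi_i(X_0'-X_0)\in\mathcal O^i_n$.

So the conditional law of $x^i$ is almost surely carried by a translate of $\mathcal O_n^i$. Consequently the $i$-th term of the sum in \eqref{chain} is at most $\E\log|\mathcal O_n^i|$. Combining \eqref{blocks}--\eqref{chain}, we obtain
$$mh+C_3\log m\ge m\Big(\sum_{i=1}^d\lambda_i^+-3d\eta\Big).$$
Letting $m\to\infty$ and then $\eta\to0$ completes the proof.
\end{proof}

\section{Dimension: Proof of Theorem \ref{Main2}}

Given $W$, the point $X_0$ has law $\mu_W$. It is therefore enough to prove both statements almost surely at $x=X_0$. Balls are closed in this section.

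\begin{proof}[Proof of Theorem \ref{Main2}(i)]
Every finite measure on $\T^d$ has upper local dimension at most $d$ almost everywhere. So we may assume that $j<d$ in \eqref{KY}. Then $\lambda:=\lambda_{j+1}<0$ and $\Sigma(\lambda)=D|\lambda|$.

Apply Lemma \ref{cover} on the time interval $[-nm,0]$, and put $r_n=r_0\e^{nm\lambda}$. Let $\Omega_n$ be the event that $X_{-nm}$ belongs to the corresponding set $\cK_n$. By the ergodic theorem for the backward shift, almost surely $\Omega_n$ occurs for all large $n$.

On $\Omega_n$, the point $X_0$ lies in one of at most $C\e^{nm(\Sigma(\lambda)+\eta)}$ closed sets of diameter at most $r_n$. These sets depend only on $W$. If such a set contains a point $x$, it is contained in $B_{r_n}(x)$. Conditioning on $W$, we get
$$\P\Big(\Omega_n\cap\big\{\mu_W(B_{r_n}(X_0))\le\e^{-nm(\Sigma(\lambda)+2\eta)}\big\}\Big)\le C\e^{-nm\eta}.$$
By the Borel--Cantelli lemma, and because $r_n$ is a geometric sequence, the upper local dimension at $X_0$ is at most $D+2\eta/|\lambda|$. Now let $\eta\to0$.
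\end{proof}

\begin{proof}[Proof of Theorem \ref{Main2}(ii)]
If $\lambda_1<0$, then $D=0$ and part (i) suffices. Let $\lambda_1>0$ and $s\in(0,D)$. The function $\Lambda$ is concave, with $\Lambda(0)=0$, $\Lambda(1)>0$ and $\Lambda(D)\ge0$. Hence $\Lambda(s)>0$. Choose $\eta\in(0,1)$ with $3\eta<\Lambda(s)$.

Since $b$ is irreducible, Lemma \ref{two} applies with $F=\R^d$. Fix $m$, $r_0$ and $w$ from that lemma. Put $\tilde w=\e^{2\eta m}w$ and $\gamma=\e^{-m(\Lambda(s)-3\eta)}$. Then
$$\E\log\tilde w(X_0,W)>0,\qquad\gamma<1.$$

We claim that there is $K<\infty$ such that, for almost every $x\in\T^d$ and all $y\ne x$,
\begin{equation}\label{drift}
\E\big(\tilde w(x,W)\dist(\varphi_m(x),\varphi_m(y))^{-s}\big)\le\gamma\dist(x,y)^{-s}+K.
\end{equation}
Write $y=x+z$ with $z\in[-\frac12,\frac12]^d$. The distance between the images is the minimum of $|\Delta_m(x,z+n)|$ over $n\in\Z^d$, and it is at most $\sqrt d$. Therefore
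$$\dist(\varphi_m(x),\varphi_m(y))^{-s}\le|\Delta_m(x,z)|^{-s}+C\sum_{n\ne0}|\Delta_m(x,z+n)|^{-d-1}.$$
By Lemma \ref{facts}(ii), iterated $m$ times, the sum has expectation at most $C_m\sum_{n\ne0}|n|^{-d-1}<\infty$. For the first term, use \eqref{contr} if $|z|\le r_0$, and Lemma \ref{quot}(iii) otherwise. This proves \eqref{drift}.

Fix $n\ge1$. Let $X'_{-nm}$ have law $\mu$ and be independent of $(X,W)$, and put $X'_t=\varphi_{-nm,t}(X'_{-nm})$. Let $\tilde w_j=\tilde w(X_{jm},\vartheta_{jm}W)$, and define
$$S_{-n}:=1,\qquad S_{j+1}:=\min(1,S_j\tilde w_j),\qquad e_j:=\E\big(S_j\dist(X_{jm},X'_{jm})^{-s}\big).$$
Since $s<d$ and $\mu$ has a bounded density, $e_{-n}$ is a finite constant that does not depend on $n$. We have $S_{j+1}\le S_j\tilde w_j$ and $S_j\le1$. So \eqref{drift} gives $e_{j+1}\le\gamma e_j+K$, and hence $e_0\le C$ uniformly in $n$.

On the other hand,
$$S_0\ge S_*:=\inf_{i\ge0}\ \tilde w_{-1}\tilde w_{-2}\cdots\tilde w_{-i},$$
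where the empty product is $1$. Because $\E\log\tilde w>0$, the ergodic theorem shows that $S_*>0$ almost surely. The variable $S_*$ depends only on $(X,W)$, and given $(X,W)$ the point $X_0'$ has law $(\varphi_{-nm,0})_*\mu$. Thus
$$\E\Big(S_*\int_{\T^d}\dist(X_0,y)^{-s}\,\big((\varphi_{-nm,0})_*\mu\big)(\dif y)\Big)\le C.$$
Let $n\to\infty$. By \eqref{sample}, lower semicontinuity of the integrand and Fatou's lemma,
$$\int_{\T^d}\dist(X_0,y)^{-s}\mu_W(\dif y)<\infty\quad\text{a.s.}$$
Hence $\mu_W(B_r(X_0))\le Cr^s$ for all $r>0$, with a finite random constant $C$. The lower local dimension at $X_0$ is therefore at least $s$. Letting $s\uparrow D$ along a sequence and using part (i), we obtain the result.
\end{proof}

\end{document}
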